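\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\Qb{\breve{\mathbb{Q}}_p}
\newcommand\Zb{\breve{\mathbb{Z}}_p}
\newcommand\HH{\mathbb{H}}
\newcommand\LL{\mathbb{L}}
\newcommand\MM{\mathbb{M}}
\newcommand\VV{\mathbb{V}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cV{\mathcal{V}}
\newcommand\ab{\mathrm{ab}}
\newcommand\inv{\mathrm{inv}}
\newcommand\st{\mathrm{st}}
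\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Algebraically trivial fibers]{On the finiteness of the locus where a
family of cycles becomes algebraically trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth projective family over a complex curve and a cycle which is
homologically trivial on the fibers. We show that, unless the class of its
normal function lies in the abelian part of the intermediate Jacobian, the
cycle has infinite order modulo algebraic equivalence on all but finitely many
fibers. The finite set does not depend on the cycle.

It follows that, in one-parameter families, the theorems of Griffiths and
Ceresa on very general members hold with finitely many exceptions, and that
Silverman's specialization theorem holds in every codimension.
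\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected complex algebraic curve, let $\pi:X\to C$ be a
smooth projective morphism, and set $\HH=R^{2q-1}\pi_*\Q(q)$, a variation of
Hodge structure of weight $-1$. Write $\CH^q(X)^0$ for the space of classes in
$\CH^q(X)\otimes\Q$ which are homologically trivial on the fibers. Each
$Z\in\CH^q(X)^0$ has an admissible normal function $\nu_Z$ and a class
$$
   [Z]\in H^1(C,\HH).
$$
Let $\HH_{\ab}$ be the largest subvariation of $\HH$ of type
$\{(-1,0),(0,-1)\}$. It is a direct summand, and its family of intermediate
Jacobians is an abelian scheme. We call $Z$ \emph{transcendental} if
$[Z]\notin H^1(C,\HH_{\ab})$. By an argument of Griffiths~\cite{Gr}, such a
cycle is not algebraically trivial on a very general fiber. Our main result
says that only finitely many fibers are exceptions.

\begin{theorem}\label{t.main}
There is a finite set $\Xi\subset C(\C)$ with the following property. If
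$t\notin\Xi$ and $Z\in\CH^q(X)^0$ is transcendental, then no non-zero multiple
of $Z_t$ is algebraically equivalent to zero on $X_t$.
\end{theorem}

If $Z_t$ is algebraically trivial, then $\nu_Z(t)$ lies, up to torsion, in the
intermediate Jacobian of a sub-Hodge structure of $\HH_t$ of level at most one.
Brosnan and Pearlstein~\cite{BP} proved that the zero locus of a single
admissible normal function is algebraic. The locus in Theorem~\ref{t.main}
involves all cycles, all their multiples and all such sub-Hodge structures at
once, so \emph{a priori} it is only countable. Its finiteness is predicted by
the Zilber--Pink conjecture for variations of mixed Hodge structure
(see~\cite{BKU}). The hypothesis on $Z$ cannot be omitted, as the case $q=1$
shows.

The first two corollaries replace ``very general'' by ``all but finitely many''
in the theorem of Griffiths~\cite{Gr} and, along a curve, in that of
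Ceresa~\cite{Ce}.

\begin{corollary}\label{c.Griffiths}
Let $(X_t)$ be a Lefschetz pencil on a smooth complex projective variety $Y$
of dimension $2q$. Suppose that the vanishing cohomology has $h^{a,b}\neq0$ for
some $a,b$ with $a-b\geq3$. Then, for all but finitely many $t$, the
restriction to $X_t$ of any codimension $q$ cycle on $Y$ with non-zero
primitive rational class has infinite order in the Griffiths group of $X_t$.
\end{corollary}

\begin{corollary}\label{c.Ceresa}
Consider a family of smooth projective curves of genus $g\geq3$ over $C$ whose
monodromy is Zariski dense in $\mathrm{Sp}_{2g}$ and whose primitive Ceresa
normal function is not torsion. Then only finitely many fibers have a Ceresa
cycle which is torsion modulo algebraic equivalence.
\end{corollary}

The third extends Silverman's theorem~\cite{Si} from sections of abelian
schemes to arbitrary cycles. It does not assume any of the conjectures needed
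to define the Beilinson--Bloch height.

\begin{corollary}\label{c.Silverman}
Suppose that $\pi$ is defined over $\overline\Q$, and let $\Lambda$ be a
subspace of $\CH^q(X)^0$ on which $Z\mapsto[Z]$ is injective. Then the points
$t\in C(\overline\Q)$ at which $\Lambda\to\CH^q(X_t)\otimes\Q$ fails to be
injective form a set of bounded height.
\end{corollary}

For abelian schemes, results of this kind are due to Masser and
Zannier~\cite{MZ}, Barroero and Capuano~\cite{BC}, and Gao and
Habegger~\cite{GH}. Their proofs use heights on the Jacobian, which is not
algebraic in our situation. The positive-dimensional part of the torsion locus
of a normal function is studied in \cite{Ha,KT,GZ2}. For the Ceresa cycle, Gao
and Zhang~\cite{GZ1} prove a Northcott property, which gives finiteness for
points of bounded degree. Families in which the Ceresa cycle can be controlled
through a point of an abelian variety are treated in~\cite{BDDS}, and Shnidman
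and Sweeting~\cite{SS} prove non-vanishing in Griffiths groups using semistable
reduction.

For points of bounded degree over a field of definition,
Theorem~\ref{t.main} follows from the open image theorem of Cadoret and
Tamagawa~\cite{CT}. The new ingredient is therefore a bound for the degree
(Theorem~\ref{t.count}), which we obtain by working at a single prime. We
emphasize that we treat algebraic equivalence and not the vanishing of the
complex Abel--Jacobi invariant, that the base is a curve, and that the set
$\Xi$ is not effective.

\subsection*{Overview}
In section~\ref{s.red} we reduce to a finite-dimensional space of cycles and a
single irreducible summand of $\HH_\C$. In section~\ref{s.disks} we show that
algebraic triviality imposes two $p$-adic analytic conditions on $t$, and we
state Theorem~\ref{t.count}: for each cycle the number of solutions is at most
a constant which does not depend on the cycle. All Galois conjugates of $t$ are
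solutions for the \emph{same} cycle, so this bounds the degree of $t$.
Theorem~\ref{t.main} and its corollaries are deduced in section~\ref{s.fin}.

The rest of the paper proves Theorem~\ref{t.count}. In
section~\ref{s.growth} we bound the growth of flat sections of tensor
constructions, linearly in the degree. In section~\ref{s.ram} we compare this
bound with an auxiliary polynomial vanishing to much higher order, and conclude
that solutions have bounded ramification. In section~\ref{s.proof} we show that
a solution, together with boundedly many of its Frobenius conjugates, is an
isolated point in a fiber of a fixed family of affinoids.

Several ideas are borrowed. Separate treatment of ramification and of Frobenius
conjugates goes back to the work of Coleman~\cite{Co} and Buium~\cite{Bu} on
the Manin--Mumford conjecture. The auxiliary polynomial is modelled on the
treatment of codimension two in \cite{CZ,NWY}, the counting argument in
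section~\ref{s.growth} on Okounkov's~\cite{Ok}, and the use of weights in
section~\ref{s.proof} on Bogomolov's homotheties~\cite{Bo}. Our use of residue
disks follows Lawrence and Venkatesh~\cite{LV}.

\subsection*{Notation}
\begin{itemize}
\item[---] Cycles have rational coefficients.
\item[---] $\bar C$ is the smooth compactification of $C$, and
$\Sigma=\bar C\setminus C$.
\item[---] $\Qb$ is the completed maximal unramified extension of $\Q_p$, with
ring of integers $\Zb$. We normalize $|p|=p^{-1}$.
\item[---] $\sigma$ is a fixed continuous automorphism of $\C_p$ lifting the
Frobenius of $\overline{\mathbb F}_p$.
\item[---] $|\cdot|_r$ is the Gauss norm of radius $r$. For a section of a
vector bundle over $\Zb[[z]]$ it is the maximum of the norms of the coordinates
in a basis.
\end{itemize}

\section{Reductions}\label{s.red}

Passing to a dense open subset of a finite cover of $C$ is injective on
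$H^1(C,\HH)$ and does not change $\HH_{\ab}$. We may therefore do this freely.
In particular, we assume that $C$ is affine and that the Zariski closure of the
monodromy group of $\HH$ is connected.

By \cite[1.13]{D2}, we can write $\HH_\C=\bigoplus\LL_i$, where the $\LL_i$ are
complex variations of Hodge structure with irreducible local systems. They stay
irreducible under further base change.

\begin{lemma}\label{l.summand}
If $Z$ is transcendental, then for some $i$ we have $F^{-1}\LL_i\neq\LL_i$ and
the component of $[Z]$ in $H^1(C,\LL_i)$ is non-zero. Any such $\LL_i$ has rank
at least $2$.
\end{lemma}

\begin{proof}
The algebra of endomorphisms of the local system $\HH$ is semisimple and
carries a Hodge structure. It acts on the mixed Hodge structure $H^1(C,\HH)$,
in which $[Z]$ is a Hodge class~\cite{Zu}. The annihilator $I$ of $[Z]$ is thus
a sub-Hodge structure, and the common kernel $\HH'$ of its elements is a
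subvariation. Since the left ideal $I$ is generated by an idempotent,
$[Z]\in H^1(C,\HH')$. If the first assertion fails, then the projector onto the
sum of those $\LL_i$ which are not contained in $F^{-1}$ belongs to $I_\C$.
Hence $\HH'\subset F^{-1}$, so $\HH'\subset\HH_{\ab}$, a contradiction.

If $\LL_i$ had rank one, then $F^{-1}\LL_i=0$. In the extension of $\cO$ by
$\LL_i$ defined by $Z$, the lift of $1$ to $F^0$ would be flat by Griffiths
transversality. So the component of $[Z]$ would vanish.
\end{proof}

From now on we fix one summand $\LL=\LL_i$ of rank at least $2$ with
$F^{-1}\LL\neq\LL$, and write $[Z]_\LL$ for the corresponding component of
$[Z]$. It suffices to prove Theorem~\ref{t.main} for the cycles with
$[Z]_\LL\neq0$.

\subsection*{The universal extension}
Choose finitely many cycles whose classes span the image of $\CH^q(X)^0$ in
$H^1(C,\HH)$. After a base change, the components $Z_1,\dots,Z_r$ of their
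supports are flat over $C$, with distinct irreducible fibers. Let $\Gamma$ be
the space of $\Q$-linear combinations of the $Z_i$ which are homologically
trivial on the fibers, and put
$$
   \Gamma^*=\{n\in\Gamma:[n]_\LL\neq0\}.
$$
Set $U=X\setminus\bigcup Z_i$. After another base change, $U\to C$ is the
complement of a relative normal crossing divisor in a smooth projective family,
and this pair has a semistable model over $\bar C$~\cite{KKMS}.

Let $\HH^{\inv}$ be the constant part of $\HH$. It is the image of
$H^{2q-1}(X,\Q(q))$. Dividing the localization sequence by it gives
\begin{equation}\label{e.ext}
   0\to\MM\to\VV\to\Gamma\to0,
\end{equation}
where $\MM=\HH/\HH^{\inv}$ and $\VV=R^{2q-1}(\pi|_U)_*\Q(q)/\HH^{\inv}$. Note
that $\LL$ is a quotient of $\MM_\C$. We write $\MM_p,\VV_p$ for the $p$-adic
\'etale realizations, and $\cM,\cV,\cL$ for the canonical extensions to
$\bar C$ of the flat bundles. Their residues are nilpotent. Let $\cV_\cL$ be
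the push-out of $\cV$ along $\cM\to\cL$.

Shrinking $C$, choose an \'etale map $\xi:C\to\mathbb A^1$ and put
$\partial=d/d\xi$. We also write $\partial$ for the associated covariant
derivatives. Choose a non-zero linear form $\omega$ on $\cV|_C$ which factors
through
$$
   \cV_\cL/F^{-1}=\cL/F^{-1}\cL\neq0 .
$$
By transversality, $\partial\omega$ vanishes on $F^0\cV$. Let $k\subset\C$ be a
finitely generated field over which all these data, including the points of
$\Sigma$, are defined.

\subsection*{Exceptional points}
Let $T$ be a smooth projective curve over a field of characteristic $0$, and
let $\delta$ be a divisor of degree zero on each component of $T$. The $p$-adic
Abel--Jacobi invariant of $\delta$ is the class of an extension of Galois
modules
$$
   0\to H^1(\bar T,\Q_p(1))\to V_\delta\to\Q_p\to0 .
$$

\begin{defn}\label{d.exc}
A point $t\in C(\bar k)$ is \emph{exceptional for} $n\in\Gamma^*$ if, over some
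finite extension of $k(t)$, there are $T$, $\delta$ and a correspondence
$\gamma$ from $T$ to $X_t$ with the following property. For every $p$, the map
$\gamma_*:H^1(\bar T,\Q_p(1))\to\MM_{p,t}$ extends to a Galois equivariant map
$V_\delta\to\VV_{p,t}$ which sends $1\in\Q_p$ to $n$.
\end{defn}

\begin{lemma}\label{l.exc}
Suppose that $Z\in\CH^q(X)^0$ has $[Z]=[n]$ with $n\in\Gamma^*$, and that $Z_t$
is algebraically trivial for some $t\in C(\C)$. If $t\in C(\bar k)$, then $t$
is exceptional for $n$. Otherwise infinitely many points are exceptional for
$n$.
\end{lemma}

\begin{proof}
Write $Z_t=\gamma_*\delta$ in $\CH^q(X_t)\otimes\Q$. The data
$Z,t,T,\delta,\gamma$ and this relation spread out over $\Spec A$ for a
finitely generated $\bar k$-algebra $A\subset\C$. Specializing at a
$\bar k$-point of a dense open subset gives data of the same kind over
$\bar k$, with the same class $[Z]$. The point $t$ is unchanged if
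$t\in C(\bar k)$, and takes infinitely many values otherwise. So we may assume
that everything is defined over a finite extension of $k$.

As $C$ is affine, the Leray spectral sequence shows that $Z-n$ is homologically
trivial on $X$. The $p$-adic Abel--Jacobi invariant of $(Z-n)_t$ therefore
comes from $H^{2q-1}(X_{\bar k},\Q_p(q))$, and its image with coefficients in
$\MM_{p,t}$ is zero. The image of the invariant of $n_t$ is the class of
\eqref{e.ext} over $n$ \cite[\S9]{Ja}. Since the Abel--Jacobi map commutes with
correspondences, this class is the push-out of $V_\delta$ along $\gamma_*$.
\end{proof}

It remains to show that only finitely many points are exceptional for some
$n\in\Gamma^*$.

\section{Normal functions on residue disks}\label{s.disks}

\subsection*{Models}
Choose a finitely generated ring $R$ with fraction field $k$ over which the
data of section~\ref{s.red} spread out. Thus $\bar C$ is smooth and proper over
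$R$, the set $\Sigma$ consists of disjoint sections, $\xi$ is \'etale, the
semistable model extends, and its logarithmic Hodge and de Rham cohomology are
locally free. To \emph{enlarge the data} will mean to replace $k$ by a finite
extension, $\Sigma$ by a larger finite set of $k$-points, and $R$ by a larger
ring. By Cassels~\cite{Ca}, there are embeddings $R\hookrightarrow\Z_p$ for
infinitely many $p$. We fix one, with $p$ odd, after all enlargements have been
made.

Let $\mathcal T$ be the Tannakian category generated by $\cV$ among logarithmic
connections on $\bar C$ with nilpotent residues. The fiber at any point of
$\bar C$ is a fiber functor. Fix $c_0\in\Sigma$, write $\cN_0$ for the fiber of
$\cN\in\mathcal T$ at $c_0$, and let $G$ be the corresponding Tannakian group.
It is a form of the Zariski closure of the monodromy of $\VV$, and it is
connected.

For $x\in\bar C(\overline{\mathbb F}_p)$, choose a coordinate $z$ identifying
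the completed local ring of $\bar C_{\Zb}$ at $x$ with $\Zb[[z]]$. We call $x$
a \emph{cusp} if it is the reduction of a point of $\Sigma$, and in that case
we take $z$ to be a local equation of $\Sigma$ over $\Z_p$. Put
$N=\nabla_{z\,d/dz}$. For $\cN\in\mathcal T$, let $S_x(\cN)$ be the
$\Qb$-vector space of analytic sections of $\cN$ on the residue disk of $x$
which are killed by a power of $N$. If $x$ is not a cusp, these are the flat
sections.

\subsection*{Results from $p$-adic cohomology}
We use the following three known facts.

\smallskip\noindent(F1) \emph{Frobenius} (\cite[\S2]{HK}, \cite[\S VI]{Fa}).
The connection $\cV_{\Q_p}$ underlies a convergent logarithmic $F$-isocrystal.
Its Frobenius $\varphi$ preserves $\cM$ and is the identity on $\Gamma$. There
is an integer $c$, depending only on $\dim X$, such that $p^c\varphi$ and
$p^c\varphi^{-1}$ are integral on $\cV_{\Z_p}$ for every local lift of
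Frobenius. By Dwork's trick, $S_x(\cN)$ maps isomorphically to the fiber at
$z=0$ for every $\cN\in\mathcal T$.

\smallskip
The Frobenius gives linear isomorphisms $\psi:S_{\sigma x}(\cV)\to S_x(\cV)$
commuting with $\sigma$, and the semilinear Frobenius of $S_x(\cV)$ is
$\varphi=\psi\sigma$. If $x$ is defined over $\mathbb F_{p^f}$, then $\psi^f$
is a linear automorphism of $S_x(\cV)$. We say that an eigenvalue of $\psi^f$
has weight $w$ if its absolute value is $p^{fw/2}$, for a fixed embedding
$\overline\Q_p\subset\C$.

\smallskip\noindent(F2) \emph{Weights} (\cite{KM}, \cite[\S6.4]{Ke}). If $x$ is
not a cusp, then $S_x(\cM)$ is pure of weight $-1$. If $x$ is a cusp, then the
kernel of $N$ on $S_x(\cM)$ has weights at most $-1$.

\smallskip\noindent(F3) \emph{Comparison.} Let $K/\Q_p$ be finite, and let
$t\in C(K)$ lie in the residue disk of $x$. Then $\VV_{p,t}$ is semistable, and
$D_{\st}(\VV_{p,t})$ is identified with the space of elements of $S_x(\cV)$
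defined over the maximal unramified subfield of $K$. The identification
respects $\varphi$ and the maps to $\Gamma$, and it respects $N$ up to a
non-zero scalar. The de Rham comparison map to the filtered space $\cV_t$ sends
$g$ to $g(t)$ if $x$ is not a cusp, and to the value at $t$ of
$\exp(-\log z(t)\,N)g$ if it is.

\smallskip
Fact (F3) is the semistable comparison theorem \cite{Ts,Ya,Be} for the
pull-back of the semistable model along $t$, combined with base change in
logarithmic crystalline cohomology and the construction of the Hyodo--Kato
isomorphism \cite[\S\S4--5]{HK}. See also \cite[\S VI]{Fa} for the relative
statement.

\subsection*{Special points}

\begin{lemma}\label{l.can}
Let $n\in\Gamma^*$. There is at most one $e_x\in S_x(\cV)$ which maps to $n$,
is killed by $N$, and is fixed by a power of $\psi$. It exists if $x$ is not a
cusp. When it exists, $\psi e_{\sigma x}=e_x=\varphi e_x$, and the function
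$\omega(e_x)$ is not identically zero.
\end{lemma}

\begin{proof}
Uniqueness and existence follow from (F2), and the identities follow from
uniqueness. Let $\mathcal K\subset\cV_\cL$ be the subconnection annihilated by
all $\partial^j\omega$. Since $\cL$ is irreducible and $\omega|_\cL\neq0$, we
have $\mathcal K\cap\cL=0$. If $\omega(e_x)=0$, then the image of $e_x$ lies in
$\mathcal K$. So $\mathcal K$ splits $\cV_\cL$ over $n$, which contradicts
$[n]_\LL\neq0$.
\end{proof}

\begin{defn}\label{d.special}
A point $t\in C(\overline\Q_p)$ with reduction $x$ is \emph{special for}
$n\in\Gamma^*$ if $e_x$ exists, $\omega(e_x)$ vanishes at $t$, and at least one
of the following holds.
\begin{itemize}
\item[(a)] The derivative of $\omega(e_x)$ vanishes at $t$.
\item[(b)] There is a subspace $B_0\subset S_x(\cM)$, stable under $\varphi$
and $N$ and with non-zero image in $S_x(\cL)$, such that $\omega(h)$ vanishes
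at $t$ for all $h\in B_0$.
\end{itemize}
\end{defn}

\begin{proposition}\label{p.special}
If $t\in C(\bar k)$ is exceptional for $n$, then its image under any embedding
$\bar k\to\overline\Q_p$ extending $k\to\Q_p$ is special for $n$.
\end{proposition}

\begin{proof}
Work over a finite extension of $\Q_p$ over which the data of
Definition~\ref{d.exc} are defined and $V_\delta$ is semistable. Put
$\Delta=D_{\st}(V_\delta)$ and $\Delta'=D_{\st}(H^1(\bar T,\Q_p(1)))$. The
weights of $\Delta'$ lie in $\{0,-1,-2\}$, and $N$ maps its weight $0$ part
isomorphically onto its weight $-2$ part~\cite{CI}. Hence $1$ has a unique lift
to the weight $0$ part of $\Delta$ which is killed by $N$. By uniqueness, this
lift is fixed by $\varphi$. By (F3), its image in $S_x(\cV)$ has the properties
which characterize $e_x$.

Let $B_0\subset S_x(\cM)$ be spanned by the image of $\Delta'$. It is stable
under $\varphi$ and $N$. By the latter property, its image under the de Rham
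comparison map is spanned by the values $h(t)$ with $h\in B_0$. Call this span
$B_0(t)$. On the de Rham realization of $V_\delta$, the step $F^{-1}$ is the
whole space, and $F^0$ surjects onto the trivial quotient. Therefore
$$
   e_x(t)\in F^{-1}\cV_t,\qquad B_0(t)\subset F^{-1}\cV_t,\qquad
   e_x(t)\in F^0\cV_t+B_0(t).
$$
So $\omega(e_x)$ and the $\omega(h)$ vanish at $t$. If $B_0$ has non-zero image
in $S_x(\cL)$, then (b) holds. If not, then $\partial\omega$ kills both
$B_0(t)$ and $F^0\cV_t$, and (a) holds.
\end{proof}

We can now state the result on which the paper rests. Its proof occupies
sections~\ref{s.growth}--\ref{s.proof}.

\begin{theorem}\label{t.count}
After enlarging the data, the following holds for every embedding
$R\hookrightarrow\Z_p$ with $p$ odd. There is an integer $d$ such that, for
each $n\in\Gamma^*$, at most $d$ points of $C(\overline\Q_p)$ are special for
$n$.
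\end{theorem}

\section{Finiteness of the exceptional locus}\label{s.fin}

In this section we assume Theorem~\ref{t.count} and prove the results of the
introduction. We need the following theorem.

\begin{theorem}[{\cite[Theorem 1.1]{CT}}]\label{t.CT}
Let $C$ be a smooth geometrically connected curve over a finitely generated
field $k$ of characteristic $0$. Let $\rho:\pi_1(C)\to\GL_m(\Z_p)$ be a
continuous representation such that $\rho(\pi_1(C_{\bar k}))$ has perfect Lie
algebra. Then, for each $d$, there are only finitely many closed points $t$ of
degree at most $d$ such that the image of the Galois group of $k(t)$ is not
open in $\rho(\pi_1(C))$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $t$ be exceptional for $n$. The $[k(t):k]$ embeddings of $k(t)$ into
$\overline\Q_p$ over $k$ give distinct points of $C(\overline\Q_p)$. All of
them are special for $n$ by Proposition~\ref{p.special}. So $[k(t):k]\leq d$.

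Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the monodromy of
$\VV$. It is an extension of a semisimple algebra \cite[4.2.9]{D1} by a
submodule $\mathfrak u$ of $\Hom(\Gamma,\MM_t)$. As $\MM$ has no invariants,
$[\mathfrak g,\mathfrak u]=\mathfrak u$, and $\mathfrak g$ is perfect. The Lie
algebra of the geometric monodromy of $\VV_p$ contains the derived algebra of
its algebraic hull $\mathfrak g\otimes\Q_p$, so it equals
$\mathfrak g\otimes\Q_p$. Thus Theorem~\ref{t.CT} applies to $\VV_p$, and it is
enough to show that the Galois image at $t$ is not open.

Suppose that it is open. Then the image $V'$ of $V_\delta\to\VV_{p,t}$ is
stable under $\mathfrak g$, and hence under monodromy. It maps onto $\Q_pn$,
with kernel $M'\otimes\Q_p$, where $M'$ is the image of $H^1(T(\C),\Q(1))$ in
$\MM_t$. So $M'$ is the fiber of a local subsystem $\MM'\subset\MM$, and the
image of $[n]$ in $H^1(C,\MM/\MM')$ is zero. But $M'_\C\subset F^{-1}$, so the
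image of $\MM'_\C$ in $\LL$ is a proper local subsystem, and is therefore zero.
This gives $[n]_\LL=0$, a contradiction.

Hence only finitely many points are exceptional, and the theorem follows from
Lemmas~\ref{l.summand} and~\ref{l.exc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.Griffiths}]
Let $C$ be the set of smooth members of the pencil. The vanishing cohomology is
an irreducible direct summand of $\HH$ and has level at least three, so it has
zero projection from $\HH_{\ab}$. A non-zero primitive class on $Y$ has
non-zero image in $H^1$ of $C$ with coefficients in this summand
\cite[XVIII, XX]{SGA}. Thus the cycles in question are transcendental.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.Ceresa}]
After a base change the family has a section, and the Ceresa cycles form a
cycle on the relative Jacobian. The primitive part of $\bigwedge^3H_1$ is
irreducible, of level three, and has no invariants. By the theorem of the fixed
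part, a normal function with these coefficients is torsion if its class
vanishes. So the cycle is transcendental.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.Silverman}]
Let $\Lambda_{\ab}\subset\Lambda$ be the subspace of cycles with class in
$H^1(C,\HH_{\ab})$. For $t\notin\Xi$, the kernel of specialization lies in
$\Lambda_{\ab}$. Choose a basis of $\Lambda_{\ab}$, clear denominators, and
project the normal functions to the abelian scheme $J(\HH_{\ab})$. We obtain
algebraic sections $P_1,\dots,P_s$ with independent classes in
$H^1(C,\HH_{\ab})$. If specialization at $t\notin\Xi$ is not injective, then
the $P_i(t)$ are linearly dependent.

The abelian scheme and the sections spread out over $C\times\Spec A$ for a
finitely generated $\overline\Q$-algebra $A\subset\C$. A relation at
$t\in C(\overline\Q)$ holds along all of $\{t\}\times\Spec A$. Specialize at a
$\overline\Q$-point of $\Spec A$. The classes of the sections remain
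independent, so the sections are independent modulo torsion and the constant
part. Their geometric N\'eron--Tate pairing is thus positive definite. By
Silverman's limit formula~\cite{Si}, the pairing of the $P_i(t)$ is positive
definite as soon as the height of $t$ is large.
\end{proof}

\section{Growth of flat sections}\label{s.growth}

Say that $\cN\in\mathcal T$ has \emph{degree at most $D$} if it is a
subquotient of a direct sum of copies of the $\cV^{\otimes i}$ with $i\leq D$.
The point of the next result is that the exponent is linear in $D$, and that
$\cN$ need not be stable under Frobenius.

\begin{proposition}\label{p.growth}
There is an integer $\kappa\geq1$, unaffected by enlarging the data, with the
following property. Let $D\geq1$ and let $\cN$ have degree at most $D$. Then,
after enlarging $R$, we have
$$
   |g|_{r^{1/p}}\leq p^{\kappa D}|g|_r
$$
for every embedding $R\hookrightarrow\Z_p$ with $p$ odd, every $x$, every
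$g\in S_x(\cN)$ and every $0<r<1$.
\end{proposition}

\begin{proof}
Let $k[G]_D$ be the span of the products of at most $D$ matrix coefficients of
$\cV_0$, with $G$ acting by right translation. Let $\cA_D\in\mathcal T$ be the
corresponding connection, and $m_D$ its rank. Since $m_D$ is eventually a
polynomial in $D$, the ratio $m_{2D}/m_D$ is bounded. Matrix coefficients embed
$\cN$ as a subbundle of a direct sum of copies of $\cA_D$. So, after enlarging
$R$, we may assume that $\cN=\cA_D$.

\smallskip\emph{Step 1: the norms are multiplicative.} On each geometric fiber
over $\bar C_k$, the product $\cA_D\otimes\cA_D\to\cA_{2D}$ is isomorphic to
multiplication in the coordinate ring of the connected group $G$. So it has no
zero divisors. The locus in $\mathbb P(\cA_D)\times_{\bar C}\mathbb P(\cA_D)$
where it vanishes is of finite type over $R$, with empty generic fiber. After
enlarging $R$ it is empty. Evaluating at the generic point of the disk of
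radius $r$, we get
\begin{equation}\label{e.mult}
   |gg'|_r=|g|_r|g'|_r\qquad\text{for }g,g'\in S_x(\cA_D).
\end{equation}

\smallskip\emph{Step 2: $\cA_{2D}$ has a Frobenius.} Put
$$
   \cP=(\cO\oplus(\cV\otimes\cV_0^\vee))^{\otimes 2D},
$$
and let $\epsilon:\cP_0\to k$ be the tensor power of the sum of the identity of
$k$ and the trace. Then $\cA_{2D}=\cP/\mathcal I$, where $\mathcal I$ is the
largest subconnection whose fiber at $c_0$ is killed by $\epsilon$. This
description persists over $\Q_p$.

Using the lift $z\mapsto z^p$ at $c_0$, the fiber $\cV_0$ acquires a Frobenius.
Hence so does $\cP$, and $\epsilon$ is invariant. The image under $\varphi$ of
the Frobenius pull-back of $\mathcal I$ is a subconnection of $\cP$ on the
rigid analytic curve $\bar C_{\Q_p}$. It is algebraic by GAGA, it has the same
rank as $\mathcal I$, and its fiber at $c_0$ is killed by $\epsilon$. So it
equals $\mathcal I$. Thus $\cA_{2D}$ inherits a Frobenius. By (F1),
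$p^{4cD}\varphi^{\pm1}$ are integral on it, provided $R$ is so large that
$\cP\to\cA_{2D}$ is a surjection of vector bundles over $R$.

\smallskip\emph{Step 3: average growth.} Put $r'=r^{1/p}$ and $m=m_{2D}$.
Computing with the lift $z\mapsto z^p$ at $x$, we find that, on
$S_x(\cA_{2D})$,
$$
   |\varphi g|_{r'}\leq p^{4cD}|g|_r,\qquad |\det\varphi|\geq p^{-4cDm}.
$$
As $\Qb$ is complete and discretely valued, this space has a basis
$g_1,\dots,g_m$ which is orthogonal for both $|\cdot|_r$ and $|\cdot|_{r'}$.
Put $\lambda_i=|g_i|_{r'}/|g_i|_r\geq1$. Then
$$
   |\det\varphi|\prod_i|g_i|_{r'}\leq\prod_i|\varphi g_i|_{r'}
   \leq p^{4cDm}\prod_i|g_i|_r ,
$$
so that $\prod_i\lambda_i\leq p^{8cDm}$.

\smallskip\emph{Step 4: conclusion.} Let $0\neq g\in S_x(\cA_D)$ and
$\lambda=|g|_{r'}/|g|_r$. By \eqref{e.mult}, the space $g\cdot S_x(\cA_D)$ has
dimension $m_D$, and each of its non-zero elements $u$ satisfies
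$|u|_{r'}\geq\lambda|u|_r$. So it meets the span of the $g_i$ with
$\lambda_i<\lambda$ only in $0$. Hence at least $m_D$ of the $\lambda_i$ are at
least $\lambda$, and $\lambda^{m_D}\leq p^{8cDm_{2D}}$. Any integer
$\kappa\geq8c\sup_D m_{2D}/m_D$ has the required property.
\end{proof}

\section{Ramification}\label{s.ram}

\subsection*{Auxiliary polynomials}
Put $\cE=\cV_\cL\oplus\cL$, and denote its elements by pairs $(v,h)$. Let
$E=\cE_0\otimes\bar k$, and let $Q=(\cL_0\oplus0)\otimes\bar k\subset E$. Call
an irreducible closed subvariety $Y\subset E$ \emph{saturated} if it is stable
under $G$ and under translation by $Q$.

For such a $Y$, the $G$-algebra $\bar k[Y]$ corresponds to a sheaf of algebras
with connection. Let $A$ be its generic fiber. It is a domain over $\bar k(C)$
and a quotient of the symmetric algebra of the generic fiber of $\cE^\vee$. The
derivation $\partial$ of $A$ preserves the image $A_D$ of the polynomials of
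degree at most $D$. Define $\ell_1,\ell_2\in A_1$ by
$$
   \ell_1=\omega(v),\qquad
   \ell_2=\begin{cases}(\partial\omega)(v)&\text{if }Y\subset\{h=0\},\\
                        \omega(h)&\text{otherwise.}\end{cases}
$$

\begin{lemma}\label{l.Siegel}
There are an integer $D\geq1$ and a non-zero $P\in A_D$ such that
$\partial^jP\in(\ell_1,\ell_2)$ for $0\leq j<\mu$, where $\mu=2\kappa D+2$.
\end{lemma}

\begin{proof}
We first check that $J=(\ell_1,\ell_2)$ defines a subscheme of codimension at
least $2$. The variety $\Spec A$ is stable under translation of $v$ by $\cL$.
Suppose that $Y\subset\{h=0\}$. The restrictions of $\omega$ and
$\partial\omega$ to $\cL$ are linearly independent, since $\cL$ is irreducible
of rank at least $2$, and the claim follows. Otherwise, the projection of $Y$
to the second factor spans a non-zero subrepresentation, hence all of it. So
$\ell_2\neq0$. The zero locus of $\ell_2$ is again stable under translation of
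$v$, so $\ell_1$ vanishes on none of its components.

Let $s=\dim Y$. Then $\dim A_D$ grows like $D^s$, while the image of $A_D$ in
$A/J$ has dimension $O(D^{s-2})$. By the Leibniz rule, the map
$P\mapsto\partial^jP\bmod J$ is $\bar k(C)$-linear on the subspace where
$P,\dots,\partial^{j-1}P$ lie in $J$. Hence the conditions of the lemma define
a subspace of $A_D$ of codimension $O(D^{s-1})$. It is non-zero when $D$ is
large.
\end{proof}

Choose such a pair $(D,P)$ for each saturated $Y$. The derivatives of $P$ span
the generic fiber of a connection, which we denote by $\cN^\vee$ with
$\cN\in\mathcal T$ (over $\bar k$). The connection $\cN$ has degree at most
$D$, and $\cN_0^\vee$ is a non-zero subrepresentation of $\bar k[Y]$. The set
$$
   Y'=\{y\in Y:\ \cN_0^\vee\text{ vanishes on }y+Q\}
$$
is a proper closed subset of $Y$. Its components are saturated, because $G$ and
$Q$ are connected. Start with $Y=E$ and with $Y=\{h=0\}$, and repeatedly pass
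from $Y$ to the components of $Y'$. This produces a \emph{finite} list of
quadruples $(Y,D,P,\cN)$.

We now make the final enlargement of the data. We require that the following
hold over $R$.
\begin{itemize}
\item[(i)] Every quadruple in the list is defined over $k$, and
Proposition~\ref{p.growth} holds for its $\cN$.
\item[(ii)] On $C$, each $\cN^\vee$ has a basis of the form
$P,\partial P,\dots,\partial^iP$. The expressions of the $\partial^jP$ for
$j<\mu$ as elements of $(\ell_1,\ell_2)$ have coefficients regular on $C$.
\item[(iii)] On $C$, the subconnection of $\cV^\vee$ generated by $\omega$ has
a basis of the form $\omega,\partial\omega,\dots,\partial^i\omega$.
\end{itemize}
Fix an embedding $R\hookrightarrow\Z_p$ with $p$ odd.

\subsection*{The bound}
A flat section $w$ of $\cE$ on a residue disk defines a point of $E(\C_p)$, by
means of an isomorphism of fiber functors. This point is well defined up to the
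action of $G$, and we denote it by $w_0$.

\begin{lemma}\label{l.orbit}
Let $w=(v,h)$, where $v$ maps to some $n\in\Gamma^*$. Then there is a quadruple
in the list such that $w_0\in Y$, the function $P(w)$ is not identically zero,
and $Y\subset\{h=0\}$ if and only if the section $h$ is zero.
\end{lemma}

\begin{proof}
Write $w_0=(v_0,h_0)$, and let $G'$ be the kernel of $G\to\GL(\cL_0)$. The map
$g\mapsto gv_0-v_0$ is a homomorphism from $G'$ to $\cL_0$ which depends only
on $n$. Its image is a $G$-stable subspace, so it is either zero or everything.
If it were zero, the part of $\cV_\cL$ over $n$ would be a representation of
the reductive group $G/G'$. It would then split, contrary to $[n]_\LL\neq0$.
Since $G'$ fixes $h_0$, the orbit of $w_0$ contains $w_0+Q$.

Suppose that $w_0\in Y$ and $P(w)=0$. Then $(\partial^jP)(w)=0$ for all $j$, so
$\cN_0^\vee$ vanishes at $w_0$, and hence on its orbit. Therefore $w_0\in Y'$.
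Start with $Y=\{h=0\}$ if $h=0$ and with $Y=E$ otherwise, and descend through
the list until $P(w)\neq0$.
\end{proof}

\begin{proposition}\label{p.ram}
There is an integer $d_0$ such that $[\Qb(t):\Qb]\leq d_0$ for every point $t$
which is special for some $n\in\Gamma^*$.
\end{proposition}

\begin{proof}
Let $v$ be the image of $e_x$ in $S_x(\cV_\cL)$. In case (a) of
Definition~\ref{d.special}, put $h=0$. Otherwise let $h$ be a non-zero element
of the image of $B_0$ in $S_x(\cL)$ with $Nh=0$. Then $w=(v,h)$ is a flat
section defined over $\Qb$ on the whole disk. Choose a quadruple as in
Lemma~\ref{l.orbit}. Both $\ell_1(w)$ and $\ell_2(w)$ vanish at $t$. So, by
(ii), the non-zero function $\Theta=P(w)$ vanishes to order at least $\mu$ at
$t$.

Evaluation at $w$ defines an element $g\in S_x(\cN)$ with
$\langle\partial^jP,g\rangle=\partial^j\Theta$. The section $P$, the vector
field $\partial$, and the inverse of the basis in (ii) are defined over $R$ and
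have poles only along $\Sigma$. On each disk their entries therefore lie in
$z^{-b}\Zb[[z]]$, for a fixed integer $b$. Put $\Theta_0=z^b\Theta$, an
analytic function on the disk. Since $|du/dz|_r\leq r^{-1}|u|_r$, there is an
integer $d_0\geq1$, depending only on the list, such that
$$
   |\Theta_0|_r\leq|g|_r\leq r^{-d_0}|\Theta_0|_r\qquad(0<r<1).
$$
Proposition~\ref{p.growth} now gives
\begin{equation}\label{e.upper}
   |\Theta_0|_{r^{1/p}}\leq p^{\kappa D}r^{-d_0}|\Theta_0|_r .
\end{equation}

Put $d_t=[\Qb(t):\Qb]$. We may assume that $d_t>1$. Then $z(t)\neq0$, and we
take $r=|z(t)|=p^{-\eta}$. The number $d_t\eta$ is a positive integer. As
$\Theta_0$ has coefficients in $\Qb$, it vanishes to order at least $\mu$ at
each of the $d_t$ conjugates of $t$. Hence
$$
   |\Theta_0|_{r^{1/p}}\geq p^{(1-1/p)\eta\mu d_t}|\Theta_0|_r .
$$
Comparing with \eqref{e.upper} and using $d_t\eta\geq1$, we obtain
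$$
   (\kappa D+1)\,d_t\eta=\tfrac12\mu\, d_t\eta\leq\kappa D+d_0\eta
   \leq\kappa D\,d_t\eta+d_0\eta .
$$
So $d_t\leq d_0$.
\end{proof}

\section{Proof of Theorem~\ref{t.count}}\label{s.proof}

Put $\rho=p^{-1/d_0}$. By Proposition~\ref{p.ram}, every special point
satisfies $|z(t)|\leq\rho$. We treat the cusps first, and then the remaining
disks.

\subsection*{Cusps}
Let $x$ be a cusp. The points in its disk which are special for $n$ are zeros
of the non-zero function $\omega(e_x)$. After multiplication by a fixed power
of $z$, this function lies in a finite-dimensional space of analytic functions
on $|z|\leq\rho$ which does not depend on $n$. Rescale to the unit disk over
$\C_p$ and choose an orthonormal basis of this space. The reductions of the
basis elements are polynomials, and their largest degree bounds the number of
zeros of any non-zero element. As there are finitely many cusps, they
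contribute a bounded number of special points.

\subsection*{Chains of conjugates}
Let $m$ be the rank of $\cV$, and put $J=2m^{2m}$. Let $\phi$ be the lift of
Frobenius to the $p$-adic completion of $C$ with $\phi^*\xi=\xi^p$. Let
$\Omega$ be the space of tuples $(t_0,\dots,t_J)$ of integral points of $C$
such that, for each $j<J$, the point $t_{j+1}$ lies in the residue disk of
$\phi(t_j)$ and
$$
   |\xi(t_{j+1})-\xi(t_j)^p|\leq\rho .
$$
This is an affinoid over $\C_p$. Parallel transport from $t_{j+1}$ to
$\phi(t_j)$, followed by Frobenius, is an analytic isomorphism
$t_{j+1}^*\cV\cong t_j^*\cV$ on $\Omega$. It induces $\psi$ on flat sections
and the identity on $\Gamma$. Using these isomorphisms, we regard the values of
$\omega$ and $\partial\omega$ at all the $t_j$ as linear forms on $t_0^*\cV$.

For a line $[n]$ in $\Gamma\otimes\C_p$, let $\cV_n\subset t_0^*\cV$ be its
preimage. For $0\leq\beta\leq m$, define closed analytic subsets
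$W'_\beta\subset W_\beta$ of $\Omega\times\mathbb P(\Gamma\otimes\C_p)$ by the
following rank conditions:
\begin{itemize}
\item[---] on $W_\beta$, the common kernel on $\cV_n$ of the forms
$\omega(t_j)$ has dimension at least $\beta+1$;
\item[---] on $W'_\beta$, the common kernel on $\cV_n$ of the forms
$\omega(t_j)$ and $\partial\omega(t_j)$ has dimension at least $\beta+1$.
\end{itemize}

Let $t$ be special for $n$, and suppose that its reduction $x$ is not a cusp.
We may take $z$ to be $\xi$ minus a Teichm\"uller constant. Then
$|z(t)|\leq\rho$ shows that $\mathbf t=(t,\sigma t,\dots,\sigma^Jt)$ is a point
of $\Omega$.

\begin{proposition}\label{p.isol}
For some $\beta$, the point $\mathbf t$ is an isolated point of the fiber over
$[n]$ of $W_\beta$ or of $W'_\beta$.
\end{proposition}

This implies Theorem~\ref{t.count}. Indeed, the number of isolated points in
the fibers of a morphism of affinoid varieties is uniformly
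bounded~\cite{Li} (see also~\cite{Ba}), and projective space is a finite union
of affinoids. To prove the proposition we need an elementary fact.

\begin{lemma}\label{l.stab}
Let $\Delta$ be a $\C_p$-vector space of dimension at most $J$, with a
$\sigma$-semilinear bijection $\varphi$ and a linear automorphism $\Psi$. Let
$T_j$ $(j\geq0)$ be subspaces with $\varphi T_j=T_{j+1}$ and $\Psi T_j=T_{j+f}$
for some $f\geq1$. Then $T_0\cap\dots\cap T_J$ is contained in every $T_j$, and
is stable under $\varphi$ and $\Psi$.
\end{lemma}

\begin{proof}
The spaces $T^{(i)}=T_0\cap\dots\cap T_i$ satisfy
$T^{(i+1)}=T_0\cap\varphi T^{(i)}$. So they are constant as soon as two
consecutive ones agree, and $T^{(J)}$ is the intersection $T$ of all the $T_j$.
Both $\varphi T$ and $\Psi T$ contain $T$, and they have the same dimension as
$T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.isol}]
Put $S=S_x(\cV)\otimes\C_p$, $M=S_x(\cM)\otimes\C_p$ and $e=e_x$. Choose
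$f\geq1$ with $\sigma^ft=t$, and put $\Psi=\psi^f$. For $g\in S$ and $j\geq0$,
let $\omega_j(\tau)(g)$ be the Taylor series of the function
$\omega(\psi^{-j}g)$ at $\sigma^jt$, in the parameter
$\tau=\xi-\xi(\sigma^jt)$. Since $\omega$ and $\psi$ are defined over $\Q_p$,
\begin{equation}\label{e.sym}
   \omega_{j+1}(\tau)(\varphi g)=\sigma\bigl(\omega_j(\tau)(g)\bigr),\qquad
   \omega_{j+f}(\tau)(\Psi g)=\omega_j(\tau)(g),
\end{equation}
where $\sigma$ acts on the coefficients. The vector $e$ is fixed by $\varphi$
and $\Psi$. By condition (iii) of section~\ref{s.ram}, a non-zero series
$\omega_j(\tau)(g)$ has order less than $m$. So, by Lemma~\ref{l.can},
$$
   \omega_j(\tau)(e)=\alpha_j\tau^a+\cdots,\qquad\alpha_j\neq0,
$$
where $1\leq a<m$ and $a$ does not depend on $j$.

Let $B\subset M$ be the common kernel of $\omega_0(0),\dots,\omega_J(0)$, and
put $\beta=\dim B$. By Lemma~\ref{l.stab}, $B$ is stable under $\varphi$ and
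$\Psi$, and it is killed by every $\omega_j(0)$. Let $\bar\omega_j$ be the form
induced by $\omega_j(0)$ on $M/B$. The forms
$\bar\omega_0,\dots,\bar\omega_J$ have no common kernel. The common kernel of
the $\omega_j(0)$ on $M\oplus\C_pe$ is $B\oplus\C_pe$. In particular,
$\mathbf t$ lies in the fiber of $W_\beta$ over $[n]$.

Suppose that $\mathbf t$ is not isolated in this fiber. Then there is a
non-constant formal arc through $\mathbf t$ in the fiber, with coordinates
$$
   \tau_j(s)=c_js^\nu+\cdots\in\C_p[[s]]\qquad(0\leq j\leq J),
$$
where $\nu\geq1$ and not all the $c_j$ are zero. Along the arc, the system of
forms $\omega_j(\tau_j(s))$ on $M\oplus\C_pe$ has the same rank as at $s=0$.
Choose a complement of $B$ in $M$ and identify it with $M/B$. The kernel of the
system is then spanned by vectors
$$
   e-\varepsilon(s)\quad\text{and}\quad h-u(s)h\quad(h\in B),
$$
with $\varepsilon\in s(M/B)[[s]]$ and $u\in s\Hom(B,M/B)[[s]]$. We have
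$$
   \omega_j(\tau_j)(\varepsilon)=\omega_j(\tau_j)(e)
   =\alpha_jc_j^as^{a\nu}+\cdots .
$$
Since the $\bar\omega_j$ have no common kernel, it follows that
\begin{equation}\label{e.eps}
   \varepsilon=\dot\varepsilon s^{a\nu}+\cdots,\qquad
   \bar\omega_j(\dot\varepsilon)=\alpha_jc_j^a\quad(0\leq j\leq J).
\end{equation}
We now distinguish two cases.

\smallskip\emph{Case 1: $\omega_0(\tau)$ is not identically zero on $B$.} We
show that $\mathbf t$ is isolated in the fiber of $W_\beta$. By \eqref{e.sym},
$$
   \omega_j(\tau)|_B=\lambda_j\tau^b+\cdots,\qquad0\neq\lambda_j\in B^\vee,
$$
where $1\leq b<m$ and $b$ does not depend on $j$. Given an arc as above, the
argument which gave \eqref{e.eps} also gives
\begin{equation}\label{e.u}
   u=\dot us^{b\nu}+\cdots,\qquad
   \bar\omega_j\circ\dot u=c_j^b\lambda_j\quad(0\leq j\leq J).
\end{equation}
Consider the space
$$
   \Delta=(M/B)^{\otimes b}\oplus(B^\vee\otimes M/B)^{\otimes a},
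$$
which has dimension at most $J$. Let $T_j\subset\Delta$ consist of the pairs
$(y_1,y_2)$ with
$$
   (1\otimes\bar\omega_j)^{\otimes a}(y_2)
   =\alpha_j^{-b}\,\bar\omega_j^{\otimes b}(y_1)\,\lambda_j^{\otimes a}.
$$
By \eqref{e.sym}, Lemma~\ref{l.stab} applies, so $T=T_0\cap\dots\cap T_J$ is
stable under $\Psi$. By \eqref{e.eps} and \eqref{e.u}, the pair
$(\dot\varepsilon^{\otimes b},\dot u^{\otimes a})$ lies in $T$: both sides of
the equation for $T_j$ are equal to $c_j^{ab}\lambda_j^{\otimes a}$.

By (F2), the first summand of $\Delta$ is pure of weight $-b$ and the second is
pure of weight $0$. So $T$ is the sum of its intersections with the two
summands, and $(\dot\varepsilon^{\otimes b},0)\in T$. This gives $c_j^{ab}=0$
for all $j\leq J$, a contradiction.

\smallskip\emph{Case 2: $\omega_0(\tau)$ is identically zero on $B$.} We show
that $\mathbf t$ is an isolated point of the fiber of $W'_\beta$. A subspace
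$B_0$ as in Definition~\ref{d.special}(b) would be contained in $B$, by
\eqref{e.sym}. Since $\cL$ is irreducible, $\omega$ does not vanish identically
on a non-zero flat section of $\cL$. So no such $B_0$ exists. Hence (a) holds,
and $a\geq2$.

By \eqref{e.sym}, every $\omega_j(\tau)$ vanishes identically on $B$. So the
derivatives $\omega_j'(0)$ kill $B\oplus\C_pe$, and $\mathbf t$ lies in the
fiber of $W'_\beta$. Take an arc as above which lies in this fiber. Along it,
the forms $\omega_j'(\tau_j)$ must vanish on the kernel of the
$\omega_j(\tau_j)$. By \eqref{e.eps},
$$
   a\alpha_jc_j^{a-1}s^{(a-1)\nu}+\cdots=\omega_j'(\tau_j)(e)
   =\omega'_j(\tau_j)(\varepsilon)=O(s^{a\nu}).
$$
So $c_j=0$ for all $j\leq J$, again a contradiction.
\end{proof}

This finishes the proof of Theorem~\ref{t.count}, and with it that of
Theorem~\ref{t.main}.

\end{document}
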